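\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb{C}}\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}\newcommand{\TT}{\mathbb{T}}
\newcommand{\bX}{\mathbf{X}}\newcommand{\bS}{\mathbf{S}}
\newcommand{\bM}{\mathbf{M}}\newcommand{\bC}{\mathbf{C}}
\newcommand{\bR}{\mathbf{R}}\newcommand{\bG}{\mathbf{G}}
\newcommand{\cA}{\mathcal{A}}\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Simp}{\mathcal{S}imp}
\newcommand{\cEnd}{\mathcal{E}nd}\newcommand{\cHom}{\mathcal{H}om}
\newcommand{\ctop}{c_{\mathrm{top}}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rk}{rk}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
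\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{exam}[prop]{Example}

\title[Instanton numbers via stable sheaves]{Instanton numbers via the Simpson compactification of rational curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\bS$ be the closure of the space of smooth rational curves of degree $d$ in the moduli space of stable sheaves on $\PP^r$. We prove two results for all $d$. First, every sheaf in $\bS$ is canonically an algebra, so that $\bS$ is a moduli space of finite maps from possibly nonreduced curves of genus zero. Next, the Chern classes of tautological bundles on $\bS$ and on the space of stable maps, pushed to the Chow variety, agree in the Fano range and are related by the Aspinwall--Morrison formula in the Calabi--Yau range. In particular, every instanton number of the quintic threefold is a Chern number of a vector bundle on $\bS$. Both results hold for all rational homogeneous varieties.
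\end{abstract}
\maketitle

\section{Introduction}

The smooth rational curves of degree $d$ in $\PP^r$, $r\ge3$, form a variety $\bX_0$. It is dense in Kontsevich's space $\bM$ of stable maps, and it has a closure $\bS$ in Simpson's space of stable sheaves. For $d=3$, Chung and Kiem \cite{CK} joined $\bM$ to $\bS$ by explicit blow-ups and blow-downs. They asked how intersection numbers depend on the compactification, and suggested that the differences should obey inductive formulae. We consider the following questions for arbitrary $d$.
\begin{enumerate}
\item The variety $\bS$ is defined as a closure. What does it parameterize?
\item How do the curve counts given by $\bS$ and by $\bM$ differ?
\end{enumerate}

In \S2, we recall the compactifications and introduce one more. A \emph{genus zero curve} is a one dimensional projective scheme $C$ with $H^0(\cO_C)=\CC$ and $H^1(\cO_C)=0$. It may be nonreduced. A finite map $g:C\to X$ is \emph{minimal} if it does not descend to a smaller genus zero curve (Definition \ref{defmin}). In \S3, we answer the first question.

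\begin{theo}\label{thmA}
Let $X$ be a polarized complex projective scheme. Minimal maps of degree $d$ to $X$ have a fine projective moduli scheme $\bR_d(X)$, and $g\mapsto g_*\cO_C$ is a closed immersion
\[ \bR_d(X)\hookrightarrow \Simp^{dm+1}(X). \]
If $X$ is rational homogeneous, then $\bR_d(X)$ is smooth over the stack of curves, and the Simpson compactification consists exactly of the minimal maps with smoothable domain.
\end{theo}

Now let $Y$ be a rational homogeneous variety and $\beta\ne0$ an effective curve class. The two compactifications $\bM_\beta$ and $\bS_\beta$ map to the Chow variety $\bC_\beta$ by $p$ and $q$ respectively. A globally generated bundle $V$ on $Y$ gives a bundle $E^M(V)$ on $\bM_\beta$ with fibers $H^0(f^*V)$. By Theorem \ref{thmA}, it also gives a bundle $E^S(V)$ on $\bS_\beta$ with fibers $H^0(F\otimes V)$. Their Chern classes express the condition that a curve lie in the zero locus of some member of a linear system of sections of $V$.

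Put $e_\lambda(E)=\sum_i\lambda^ic_{\rk E-i}(E)$. For globally generated bundles $V_1,\dots,V_s$, define
\[
\kappa_\beta=p_*\Big(\prod_a e_{\lambda_a}(E^M(V_a))\cap[\bM_\beta]\Big),\qquad
\sigma_\beta=q_*\Big(\prod_a e_{\lambda_a}(E^S(V_a))\cap[\bS_\beta]\Big)
\]
in $A_*(\bC_\beta)_\QQ[\lambda_1,\dots,\lambda_s]$. Let $\mu_m$ denote multiplication of cycles by $m$. In \S4, we prove the following inductive formula.

\begin{theo}\label{thmB}
Suppose that $\Delta=c_1(Y)-\sum_a c_1(V_a)$ is nef. Then
\[
\kappa_\beta=\sigma_\beta\quad\text{if }\Delta\cdot\beta>0,\qquad\quad
\kappa_\beta=\sum_{m\mid\beta}\frac1{m^3}\,\mu_{m*}\sigma_{\beta/m}\quad\text{if }\Delta\cdot\beta=0.
\]
\end{theo}

In \S5, we apply this to Calabi--Yau zero loci of any dimension and to local Calabi--Yau varieties. The basic case is the quintic threefold. Its instanton numbers $n_d$ are defined from its Gromov--Witten invariants $N_d$ by $N_d=\sum_{m|d}n_{d/m}/m^3$.

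\begin{coro}\label{quintic}
Let $\bS_d$ be the Simpson compactification for $\PP^4$, an irreducible projective variety of dimension $5d+1$. For every $d$,
\[ n_d=\int_{\bS_d}c_{5d+1}\big(E^S(\cO(5))\big). \]
\end{coro}

The right side involves no virtual class, no automorphisms and no correction for multiple covers. Clemens' finiteness conjecture is not assumed.

For $d\le2$ the corollary is the classical count of lines and conics. For $d=3$ it amounts to the count of Ellingsrud and Str{\o}mme \cite{ES} on the Hilbert scheme of twisted cubics. Higher degrees were reached by passing to stable maps \cite{Kon}, which give $N_d$ rather than $n_d$. Katz \cite{Katz} conjectured that $n_d$ is the Donaldson--Thomas invariant of stable sheaves on the threefold itself. Our formula uses sheaves on the ambient space instead, and we do not compare it with the Donaldson--Thomas class. The hypothesis on $\Delta$ cannot be dropped (Example \ref{conics}).

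The closest precedents for Theorem \ref{thmA} concern degree at most three. The sheaves were described in \cite{FT,CK,CHK}. Heinrich, Skjelnes and Stevens \cite{HSS} identified the twisted cubic component for $\PP^3$ with H{\o}nsen's space \cite{Ho} of generically embedded Cohen--Macaulay curves. In higher degree a minimal map need not be generically an embedding. That $\bM\dashrightarrow\bS$ is defined away from nonreduced cycles, for all $d$, was observed in \cite{CCC}.

The proof of Theorem \ref{thmB} needs no factorization of $\bM\dashrightarrow\bS$. We represent both sides by cycles on a vector bundle over $\bC_\beta$, show that their components correspond to the divisors of $\beta$, and find the coefficients by degenerating to the normal bundle of a single curve. The plan of working over the space of cycles and reducing to local curves comes from Pardon \cite{Pa}, who carries it out by deforming complex structures.

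\section{Compactifications of the space of rational curves}

We work over $\CC$. Chow groups have rational coefficients, and we use the intersection theory of \cite{Fu,Vi,EG1}.

\subsection{Stable maps and cycles}
The stack $\bM_\beta=\overline{\mathcal M}_{0,0}(Y,\beta)$ is smooth and irreducible of dimension $c_1(Y)\cdot\beta+\dim Y-3$, and its general member has domain $\PP^1$ \cite{FP,KP}. We will need the formula of Aspinwall and Morrison, in the form proved by Manin \cite{Ma}:
\begin{equation}\label{AM}
\int_{\overline{\mathcal M}_{0,0}(\PP^1,j)}c_{2j-2}\big(H^1(h^*\cO(-1))^{\oplus2}\big)=\frac1{j^3}.
\end{equation}
Here and below, a bundle is sometimes denoted by its fiber.

Chow varieties are taken to be seminormal as in \cite[I.3]{Kol}, so they do not depend on a projective embedding. Push-forwards to them are computed on the normalization of the source. We also use the localization theorem \cite{EG2}: if $\CC^*$ acts on a quasi-projective scheme, then push-forward from the fixed locus is an isomorphism on equivariant Chow groups once the equivariant parameter is inverted.

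\subsection{Stable sheaves}
A one dimensional sheaf $F$ with $\chi(F)=1$ is stable if and only if $\chi(G)\le0$ for all $G\subsetneq F$. This does not depend on the polarization. Equivalently, every nonzero quotient of $F$ has $\chi\ge1$. Such a quotient has a nonzero section, so
\begin{equation}\label{star}
F\text{ stable},\ \chi(F)=1,\ H^0(Q)=0\quad\Longrightarrow\quad \Hom(F,Q)=0 .
\end{equation}
Stable sheaves have only scalar endomorphisms, and $\Simp^{dm+1}(X)$ is a fine projective moduli scheme \cite[Chapter 4]{HL}.

We call a sheaf \emph{acyclic} if all its cohomology vanishes, including $H^0$. We often use that for sheaves of dimension at most one, the vanishing of $H^1$ passes to quotients. It therefore survives tensoring with a globally generated bundle.

\subsection{Minimal maps}
A genus zero curve has no embedded or isolated points, because $h^0(\cO_C)=1$.

\begin{defi}\label{defmin}
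A finite map $g:C\to X$ from a genus zero curve is \emph{minimal} if there is no $\cO_X$-subalgebra $G\subsetneq g_*\cO_C$ such that $\Spec G$ is a genus zero curve.
\end{defi}

\begin{lemm}\label{hull}
Let $g:C\to X$ be a finite map from a genus zero curve. Then $A=g_*\cO_C$ has a smallest subsheaf $G$ with $\chi(G)\ge1$. It is a stable subalgebra, and $\Spec G$ is a genus zero curve. In particular, $g$ is minimal if and only if $A$ is stable.
\end{lemm}

\begin{proof}
If $G'\subset A$ and $\chi(G')\ge1$, then $H^0(G')=\CC\cdot1$, $H^1(G')=0$, and $A/G'$ is acyclic. Choose such a subsheaf $G$ of least multiplicity. A proper subsheaf of $G$ has either smaller multiplicity or finite colength, so it has $\chi\le0$. Thus $G$ is stable. By \eqref{star}, $\Hom(G,A/G')=0$, so $G\subset G'$ for every $G'$ as above.

In particular, $\cHom(G,A/G)$ has no global sections. By \eqref{star} again, the map $G\to\cHom(G,A/G)$ given by multiplication is zero. Hence $G$ is a subalgebra.
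\end{proof}

For instance, closed immersions are minimal, and a map from $\PP^1$ is minimal if and only if it is birational onto its image. The \emph{Simpson compactification} $\bS_\beta$ is the reduced closure of the locus of sheaves $g_*\cO_{\PP^1}$, where $g:\PP^1\to Y$ has class $\beta$ and is birational onto its image. It is empty if there is no such $g$. For $Y=\PP^r$ with $r\ge3$, it is the closure of $\bX_0$.

\section{From Simpson to minimal maps}

In this section we prove Theorem \ref{thmA}. We begin by comparing two limits of the same family of sheaves. Let $\Lambda$ be the local ring of a smooth complex curve at a point, with uniformizer $t$ and fraction field $K$.

\begin{lemm}\label{lattice}
Let $\cF$ and $\cA$ be $\Lambda$-flat families of one dimensional sheaves on $X$, with $\cF_K=\cA_K$ and $\chi=1$. Suppose that the special fiber $F$ of $\cF$ is stable and that the special fiber $A$ of $\cA$ has $h^0(A)=1$. Multiply $\cF$ by a power of $t$ so that $\cF\subset\cA$ and $\cF\not\subset t\cA$. Then
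\begin{enumerate}
\item $H^0(\cF)=H^0(\cA)$ and $H^1(F)=0$;
\item the map $F\to A$ has acyclic kernel, and its image has $\chi=1$.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $J$, $G$ and $Q$ be the kernel, image and cokernel of $F\to A$. Since $G$ is a nonzero quotient of $F$, we have $1\le\chi(G)\le h^0(G)\le h^0(A)=1$. So $\chi(G)=1$, $\chi(J)=0$, and $Q$ is acyclic.

The sheaf $P=\cA/\cF$ is killed by a power of $t$, with $P/tP=Q$ and $\ker(t|_P)\cong J$. Each $t^iP/t^{i+1}P$ is a quotient of $Q$, so $H^1(P)=0$. Each $\ker t^{i+1}/\ker t^i$ embeds in $J\subsetneq F$, so $\chi(P)\le0$. Hence $P$ is acyclic and $H^*(\cF)=H^*(\cA)$. It follows that $H^*(F)\to H^*(A)$ is an isomorphism. This gives $H^1(F)=0$ and $H^0(J)=0$, so $J$ is acyclic.
\end{proof}

\subsection{The closed immersion}
A family of minimal maps over $T$ is a finite map $\cC\to X\times T$, with $\cC$ flat over $T$, whose geometric fibers are minimal.

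\begin{prop}\label{closed}
Families of minimal maps of degree $d$ are represented by a closed subscheme $\bR_d(X)$ of $\Simp^{dm+1}(X)$.
\end{prop}

\begin{proof}
Let $U\subset\Simp^{dm+1}(X)$ be the open set where $H^1=0$. The direct image on $U$ of a universal sheaf is invertible and commutes with base change. After twisting by its inverse, we see that $U$ represents families $\cF$ together with a generator $1$ of the direct image. By Lemma \ref{hull}, a family of minimal maps is the same as such a pair with a commutative associative product $\cF\otimes\cF\to\cF$ having $1$ as unit. Homomorphisms into a flat sheaf are represented by a linear scheme \cite[7.7.8]{EGA}, and the algebra axioms are closed conditions. So the functor is represented by a scheme $\bR$, affine and of finite type over $U$. It remains to show that $\bR\to\Simp^{dm+1}(X)$ is a proper monomorphism.

\emph{Monomorphism.} It suffices to prove that two products on a pair $(\cF,1)$ over a local Artin $\CC$-algebra coincide. By induction on the length, they agree modulo an ideal $I\cong\CC$. Their difference is then a map $F\otimes F\to I\cF\cong F$ which vanishes on $F\otimes1$, where $F$ is the closed fiber. In other words, it is a map
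\[ F\longrightarrow\ker\big(\cEnd(F)\xrightarrow{\ \phi\mapsto\phi(1)\ }F\big). \]
The target has no global sections, because global endomorphisms of $F$ are scalars. So the difference is zero by \eqref{star}.

\emph{Properness.} Let $\cF$ be a family of stable sheaves over $\Lambda$ such that $\cF_K$ is an algebra. Embed $\cF_K$ in $\cEnd(\cF)_K$ by multiplication, and put
\[ \cA=\cF_K\cap\cEnd(\cF). \]
This is a coherent commutative algebra, flat over $\Lambda$, with $\cA_K=\cF_K$. Since $\cEnd(\cF)/\cA$ has no $t$-torsion, we have injections
\[ \cA/t\cA\hookrightarrow\cEnd(\cF)/t\,\cEnd(\cF)\hookrightarrow\cEnd(F). \]
Hence $h^0(\cA/t\cA)=1$. By Lemma \ref{lattice}, some $t^k\cF$ lies in $\cA$ and contains $1$. But $t^k\cF$ is an $\cA$-module, so it equals $\cA$. Therefore $\cA$ has stable fibers, and $\Spec\cA$ is the required extension.
\end{proof}

Consequently every $F\in\bS_\beta$ has $H^1(F)=0$. For globally generated $V$, the spaces $H^0(F\otimes V)=H^0(C,g^*V)$ therefore form a bundle $E^S(V)$ of rank $c_1(V)\cdot\beta+\rk V$. We always define it by the universal minimal map, so that $E^S(\cO)=\cO$.

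\subsection{Local structure}
We finish the proof of Theorem \ref{thmA}. Let $g:C\to Y$ be minimal. The obstruction to extending $g$ over an infinitesimal deformation of $C$ lies in $H^1(g^*T_Y)$, which vanishes as $T_Y$ is globally generated. Hence $\bR_d(Y)$ is smooth over the algebraic stack of all proper curves \cite{Stacks}. Smooth pull-back commutes with taking closures. So the closure of the locus where $C\cong\PP^1$ is the locus where $C$ is smoothable. \qed

\begin{coro}
Up to smooth morphisms, the singularity of $\bR_d(Y)$ at $g:C\to Y$ is that of the Hilbert scheme of $\PP^d$ at an arithmetically Cohen--Macaulay embedding of $C$ of degree $d$.
\end{coro}

\begin{proof}
Two general sections of $L=g^*\cO_Y(1)$ define a finite flat map $h:C\to\PP^1$. As $C$ has genus zero,
\begin{equation}\label{split}
h_*\cO_C\cong\cO\oplus\cO(-1)^{\oplus(\deg h-1)}.
\end{equation}
So $\bigoplus H^0(L^n)$ is a free $\CC[x,y]$-module with generators in degrees $0$ and $1$, and $L$ embeds $C$ in $\PP^d$ as stated. Near this embedding the Hilbert scheme equals $\bR_d(\PP^d)$. Both schemes are smooth over the stack of curves.
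\end{proof}

For $d\le3$ these Hilbert schemes are smooth at such curves \cite{El}. This recovers the smoothness of $\bS$ found in \cite{FT,CK}.

\section{From Kontsevich to Simpson}

In this section we prove Theorem \ref{thmB}. First we find a part of $E^M$ which is always seen by $E^S$. Next we use it to localize both top Chern classes on a set of the expected dimension. Finally we compare the multiplicities.

\subsection{Two targets}
Let $Y'$ be the total space of $W=\cO_Y(1)^{\oplus4}$, and put $V=V_1\oplus\dots\oplus V_s\oplus W$. Then $c_1(Y')-c_1(V)=\Delta$. A general map $\PP^1\to Y'$ of any nonzero effective class is an embedding, because four general sections of a positive line bundle embed $\PP^1$ in $\PP^3$. We will work with two smooth families $\cY\to T$, each with an action of a torus $\TT$.
\begin{enumerate}
\item[(I)] $T$ is a point and $\cY=Y'$. The first $s$ factors of $\TT=(\CC^*)^{s+1}$ scale the bundles $V_a$. The last factor scales $Y'$ and $W$, preserving the tautological section of $W$.
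\item[(II)] $T=\mathbb A^1$, and $\cY$ is the deformation of $Y'$ to the normal bundle $N$ of a smooth rational curve $\Sigma\subset Y'$. Thus $\cY_t=Y'$ for $t\ne0$, and $\cY_0$ is the total space of $N$. The torus $\TT=\CC^*$ scales $t$. Let $\chi$ be the nontrivial character for which the tautological section of $N\otimes\chi$ on $\cY_0$ is invariant. We linearize the pull-back of $V$ by twisting it with $\chi$.
\end{enumerate}
In both cases $\cY$ is affine over $Y$, and we measure curve classes in $H_2(Y)$. Adjoining homogeneous algebra generators to the coordinates of $Y$ gives an equivariant locally closed embedding $\cY\subset\PP^n\times T$.

Until \S\ref{end}, $\bM_\gamma$ and $\bC_\gamma$ denote the spaces of stable maps and cycles of class $\gamma$ in the fibers of $\cY\to T$. Likewise $\bS_\gamma$ denotes the closure of the smooth rational curves among stable sheaves with proper support in the fibers. The maps $p$ and $q$ are proper.

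The bundles $T_Y$, $W$, $T_\Sigma$ and $N$ are globally generated, so $H^1(f^*T_{\cY/T})=0$ for every stable map $f$. Thus $\bM_\gamma$ is smooth over $T$. It is irreducible, since its general fiber is a vector bundle over the space of stable maps to $Y$. Embeddings of $\PP^1$ form a dense open substack $\bM_\gamma^\circ$. We abbreviate $E^M(V)$ and $E^S(V)$ to $E^M_\gamma$ and $E^S_\gamma$. Then
\begin{equation}\label{vdim}
\dim\bM_\gamma-\rk E^M_\gamma=\Delta\cdot\gamma+\text{a constant independent of }\gamma .
\end{equation}

\subsection{Folding}
Let $f:C\to\cY$ be a stable map with reduced image $D$. Let $\widetilde D$ be the universal cover of the seminormalization of $D$. It is a tree of smooth rational curves, possibly infinite, whose branches meet like coordinate axes. The free group $\pi_1(D)$ acts freely on its set of components.

Since $C$ is seminormal and simply connected, $f$ lifts to $\tilde f:C\to\widetilde D$. The image $C^\flat=\tilde f(C)$ is a reduced genus zero curve. We call $g:C^\flat\to\cY$ the \emph{folding} of $f$, by analogy with Stallings' folding of graphs \cite{St}. Pull-back gives a subspace
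\[ E^\flat_f:=H^0(C^\flat,g^*V)\subset H^0(C,f^*V). \]
If $\beta^\flat=g_*[C^\flat]$, then $\dim E_f^\flat=\rk E^M_{\beta^\flat}$.

\begin{lemm}\label{fold}
Every subsheaf of $f_*\cO_C$ with $\chi\ge1$ contains $g_*\cO_{C^\flat}$.
\end{lemm}

\begin{proof}
Apply Lemma \ref{hull} to the Stein factorization of $f$. The smallest such subsheaf $G$ defines a reduced genus zero curve $C'=\Spec G$, and $f$ factors through a surjection $C\to C'$. A connected reduced curve with $H^1(\cO)=0$ is seminormal and simply connected. So $\tilde f$ factors as $C\to C'\to C^\flat$.
\end{proof}

\begin{exam}
By the lemma, every folding is a minimal map. Let $D$ be a rational curve with a node whose branches are $x,y\in\PP^1$. Glue $x$ on one copy of $\PP^1$ to $y$ on a second copy. The result is a minimal map of degree two onto $D$. Maps of this kind are responsible for Pandharipande's observation that $n_{10}$ is not simply a number of rational curves \cite[\S9.2]{CoK}.
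\end{exam}

Let $\bG_\gamma$ be the normalization of the closure of $\bM^\circ_\gamma$ in $\bM_\gamma\times\bS_\gamma$. It is proper and birational over both factors.

\begin{lemm}\label{theta}
The identification $E^S_\gamma=E^M_\gamma$ over $\bM_\gamma^\circ$ extends to a homomorphism $\theta:E^S_\gamma\to E^M_\gamma$ on $\bG_\gamma$. At any point lying over $f\in\bM_\gamma$, the image of $\theta$ contains $E^\flat_f$.
\end{lemm}

\begin{proof}
Take a curve germ $\Spec\Lambda\to\bG_\gamma$ with generic point in $\bM^\circ_\gamma$. It gives a family $\cF$ of stable sheaves, and a family $\mathbf f:\cC\to\cY\times_T\Spec\Lambda$ of stable maps with special member $f$. Since $R^1\mathbf f_*\cO_\cC=0$, the flat family $\cA=\mathbf f_*\cO_\cC$ has special fiber $f_*\cO_C$.

Both $H^0(\cF)$ and $H^0(\cA)$ are generated by $1$. So no rescaling occurs in Lemma \ref{lattice}, and $\cF\subset\cA$. Thus $\theta$ has no pole along any such germ, and it is regular because $\bG_\gamma$ is normal.

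Every point of $\bG_\gamma$ lies on such a germ. Let $J$ and $G$ be the kernel and image of $F\to f_*\cO_C$. As $J$ is acyclic, $H^1(J\otimes V)=0$, so the image of $\theta$ is $H^0(G\otimes V)$. As $\chi(G)=1$, this contains $E^\flat_f$ by Lemma \ref{fold}.
\end{proof}

\subsection{Sections of the dual bundles}
Fix $\beta$. Choose a $\TT$-equivariant vector bundle $\cB$ on the quasi-projective scheme $\bC_\beta$, with an equivariant surjection
\[ \cB\longrightarrow p_*\big((E^M_\beta)^\vee\big). \]
For $z\in\bC_\beta$ and $f\in p^{-1}(z)$, evaluation at $f$ and restriction give a linear map
\[ \ell_f:\cB_z\longrightarrow (E^\flat_f)^\vee . \]

\begin{lemm}\label{trace}
The folding of $f$ and the map $\ell_f$ are constant on each connected component of $p^{-1}(z)$. Moreover, $\ell_f$ is surjective.
\end{lemm}

\begin{proof}
Let $U\subset\cY$ be an analytic neighborhood of $D=|z|$ which deformation retracts onto $D$, and let $\widetilde U$ be its universal cover. The group $H_2(\widetilde U)$ is free on the components of $\widetilde D$. Fix a lift $\tilde f$ and put $\alpha=\tilde f_*[C]\in H_2(\widetilde U)$. The stabilizer of $\alpha$ in $\pi_1(D)$ acts freely on a finite set of components. It is therefore trivial, as $\pi_1(D)$ is torsion free.

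Stable maps into $U$ together with a lift to $\widetilde U$ form a covering space of the open substack of maps into $U$. The class of the lift is locally constant on it. So the maps having a lift of class $\alpha$ form an open and closed substack $\bM(\alpha)$ of the maps into $U$. On $\bM(\alpha)$ this lift is unique, and hence varies holomorphically.

Every $f'\in\bM(\alpha)\cap p^{-1}(z)$ has the same folding $C^\flat$, namely the support of $\alpha$. Consider a family of such maps over a smooth complete curve. Its total space is seminormal, so it maps holomorphically to $C^\flat$. For $b\in\cB_z$ and $s\in E^\flat_f$, the pairing of $b$ with the pull-back of $s$ is then a holomorphic function on the base, and so it is constant. This proves the first assertion.

For the second, take $\tilde x\in C^\flat$ over a smooth point $x$ of $D$, and a section $\xi$ of $V^\vee$ near $x$. Choose a small polydisc $\Omega\times\Omega'$ centered at $x$, with $\dim\Omega=1$, whose closure meets $D$ in $\overline\Omega\times\{0\}$. Regard it as a neighborhood of $\tilde x$ in $\widetilde U$. If $f'\in\bM(\alpha)$ has cycle close to $z$, its image misses $\overline\Omega\times\partial\Omega'$. Hence
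\[ (\tilde f')^{-1}(\Omega\times\Omega')\longrightarrow\Omega \]
is proper and generically finite. To $s\in H^0(f'^*V)$ we assign the value at $0\in\Omega$ of the trace of the function $\langle\xi,s\rangle$.

The trace of a holomorphic function under a proper generically finite map to a manifold is holomorphic. Applying this over charts of the smooth stack $\bM(\alpha)$, we obtain a holomorphic section of $(E^M_\beta)^\vee$. Extend it by zero outside $\bM(\alpha)$. It is then defined on the full preimage of a neighborhood of $z$. By GAGA for the proper map $p$, its value at $f$ comes from $\cB_z$.

On $E^\flat_f$ this value is $s\mapsto k\langle\xi,s(\tilde x)\rangle$, where $k>0$ is the coefficient in $\alpha$ of the component through $\tilde x$. Since $C^\flat$ is reduced, these functionals span $(E^\flat_f)^\vee$.
\end{proof}

The same bundle $\cB$ also provides sections in lower degrees.

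\begin{lemm}\label{lower}
Let $\beta=m\gamma$. There is a canonical homomorphism $(\mu_mp)^*\cB\to(E^M_\gamma)^\vee$ on $\bM_\gamma$ with the following property. For each $f'\in\bM_\gamma$, the induced map to $(E^\flat_{f'})^\vee$ equals $\ell_f$ for some $f\in\bM_\beta$ which has cycle $m\,p(f')$ and the same folding as $f'$.
\end{lemm}

\begin{proof}
We may assume $m\ge2$. \'Etale locally on $\bM_\gamma$, choose a section of the universal curve through smooth points of noncontracted components. Along this section, glue $m$ copies of the universal curve to a fixed contracted $m$-pointed $\PP^1$, or to each other if $m=2$. We get a family of stable maps $f$ of class $\beta$. Each factors through a surjection onto the domain of $f'$, so it has the same folding. The dual of the pull-back $H^0(f'^*V)\to H^0(f^*V)$ defines the homomorphism locally.

Over $f'\in\bM_\gamma^\circ$, the result is $\ell_f$ for a point $f$ of the connected fiber $\overline{\mathcal M}_{0,0}(\PP^1,m)$. By Lemma \ref{trace} it is independent of the choices. Since $\bM_\gamma^\circ$ is dense, the local homomorphisms glue.
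\end{proof}

\subsection{Localized cycles}
Let $I$ be the set of classes $\gamma=\beta/m$ with $\Delta\cdot\gamma=\Delta\cdot\beta$. So $I=\{\beta\}$ if $\Delta\cdot\beta>0$, and otherwise $I$ consists of all integral classes $\beta/m$. By \eqref{vdim}, the number
\[ \nu=\dim\bM_\gamma-\rk E^M_\gamma+\rk\cB \]
is the same for all $\gamma\in I$.

We denote the total space of $\cB$ by the same letter. For $\gamma\in I$, Lemma \ref{lower} gives an invariant section of $(E^M_\gamma)^\vee$ on $\bM_\gamma\times_{\bC_\beta}\cB$. Applying $\theta^\vee$ gives an invariant section of $(E^S_\gamma)^\vee$ on $\bG_\gamma\times_{\bC_\beta}\cB$. Let $Z\subset\cB$ be the union of the images of all their zero loci. It is closed and $\TT$-invariant. By Lemmas \ref{theta} and \ref{lower},
\begin{equation}\label{fiber}
Z\cap\cB_z\subset\bigcup_{f\in p^{-1}(z)}\ker\ell_f .
\end{equation}
By Lemma \ref{trace}, the right side is a finite union of linear spaces.

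Over $\bM^\circ_\gamma$ the homomorphism of Lemma \ref{lower} is surjective, and its kernel is a vector bundle which maps injectively to $\cB$. Let $Z_\gamma\subset Z$ be the closure of its image. It is irreducible of dimension $\nu$ and lies over $\mu_mp(\bM_\gamma)$.

\begin{prop}\label{dimension}
We have $\dim Z=\nu$, and the components of dimension $\nu$ are the $Z_\gamma$ with $\gamma\in I$.
\end{prop}

\begin{proof}
Let $f\in\bM_\beta$, and let $C_1,\dots,C_k$ be the components of $C^\flat$. Then $p(f)=\sum m_i\,g_*[C_i]$ with all $m_i\ge1$. Since $\Delta$ is nef, $\Delta\cdot\beta^\flat\le\Delta\cdot\beta$.

Inserting a contracted $\PP^1$ wherever three or more branches meet turns $g$ into a stable map of class $\beta^\flat$. Its domain is reducible if $k\ge2$. So for each of the finitely many types $(\beta^\flat,m_1,\dots,m_k)$, the cycles $p(f)$ lie in a closed set of dimension at most $\dim\bM_{\beta^\flat}-\epsilon$. Here $\epsilon=1$ if $k\ge2$, and $\epsilon=0$ if $k=1$.

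Let $Z'$ be a component of $Z$, and let $B'$ be the closure of its image in $\bC_\beta$. Take a general $z\in B'$. By \eqref{fiber}, a top dimensional component of $Z'\cap\cB_z$ lies in some $\ker\ell_f$. As $z$ is general, $B'$ lies in the closed set attached to the type of $f$. Since $\ell_f$ is surjective, \eqref{vdim} gives
\[
\dim Z'\le\dim\bM_{\beta^\flat}-\epsilon+\rk\cB-\rk E^M_{\beta^\flat}
=\nu-\epsilon-\Delta\cdot(\beta-\beta^\flat)\le\nu .
\]
If $\dim Z'=\nu$, then $k=1$, the class $\gamma=\beta^\flat$ belongs to $I$, and $B'=\mu_mp(\bM_\gamma)$. A general $z\in B'$ is then a multiple of a smooth curve. So $p^{-1}(z)$ is connected, and \eqref{fiber} involves a single linear space. Hence $Z'=Z_\gamma$.
\end{proof}

Take the localized top Chern classes \cite[\S14.1]{Fu} of our two sections, multiply them by $(-1)^{\rk E^M_\gamma}$, and push them forward to $Z$. We obtain classes
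\[ \tilde\kappa_\gamma,\ \tilde\sigma_\gamma\in A^\TT_\nu(Z)=\bigoplus_{\gamma'\in I}\QQ\,[Z_{\gamma'}]. \]
Put
\[ \kappa'_\gamma=p_*\big(\ctop(E^M_\gamma)\cap[\bM_\gamma]\big),\qquad
\sigma'_\gamma=q_*\big(\ctop(E^S_\gamma)\cap[\bS_\gamma]\big) \]
in $A_*^\TT(\bC_\gamma)$. Under $A_*^\TT(Z)\to A_*^\TT(\cB)\cong A_*^\TT(\bC_\beta)$, the classes $\tilde\kappa_\gamma$ and $\tilde\sigma_\gamma$ map to $\mu_{m*}\kappa'_\gamma$ and $\mu_{m*}\sigma'_\gamma$.

Both cycles lie over $\mu_mp(\bM_\gamma)$. Over $\bM_\gamma^\circ$ the two sections coincide and are transverse to zero. Since $\dim\bM_{\gamma'}$ increases with the degree of $\gamma'\in I$, we get
\begin{equation}\label{triangular}
\tilde\kappa_\gamma\equiv\tilde\sigma_\gamma\equiv(-1)^{\rk E^M_\gamma}[Z_\gamma]
\quad\text{modulo the }[Z_{\gamma'}]\text{ with }\deg\gamma'<\deg\gamma .
\end{equation}
Define rational numbers $b_\gamma$ by
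\begin{equation}\label{defect}
\tilde\kappa_\beta-\sum_{\beta/m\in I}\frac1{m^3}\,\tilde\sigma_{\beta/m}=\sum_{\gamma\in I}b_\gamma[Z_\gamma].
\end{equation}

The $b_\gamma$ are multiplicities at generic points, so they do not depend on the torus action. They do not depend on $\cB$ either. Indeed, if $\cB'$ is another choice, then locally on $\bC_\beta$ there is a surjection $\cB\oplus\cB'\to\cB$ compatible with the maps to $p_*((E^M_\beta)^\vee)$, and all our cycles pull back under it. Away from $t=0$, the family (II) is the product of (I) with $\CC^*$. Therefore \emph{the numbers $b_\gamma$ are the same for} (I) \emph{and for} (II), whatever the curve $\Sigma$.

\subsection{Degeneration to a local curve}

\begin{lemm}\label{local}
Consider the family {\rm(II)} for a curve $\Sigma$ of class $\gamma$ with $\Delta\cdot\gamma=0$. Let $\tau=c_1(\chi)$ and $w=\rk V-\rk N+2$. After inverting $\tau$, the Gysin restrictions to $t=0$ are
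\[
\kappa'_{j\gamma}|_0=\frac{\tau^w}{j^3}\,[j\Sigma],\qquad
\sigma'_{\gamma}|_0=\tau^w[\Sigma],\qquad
\sigma'_{j\gamma}|_0=0\quad(j\ge2),
\]
where $[j\Sigma]$ is the class of the point $j\Sigma$ of the Chow variety of $\cY_0$.
\end{lemm}

\begin{proof}
The bundle $N$ is globally generated of rank at least two, so it has a subbundle $\cO(-2)$. Let $V'=N/\cO(-2)$. Then $\deg V'=\deg N+2=\deg V|_\Sigma$, because $\Delta\cdot\gamma=0$.

For a genus zero curve mapping to $\cY_0$, let $h$ be its projection to $\Sigma$. For a globally generated bundle $H$ on $\Sigma$, let $E(H)$ be the bundle with fibers $H^0(h^*H)\otimes\chi$, on the special fiber of either $\bM_{j\gamma}$ or $\bS_{j\gamma}$. There is an exact sequence $0\to\cO^{\oplus(\rk H-1)}\to H\to\det H\to0$, so $\ctop E(H)=\tau^{\rk H-1}\ctop E(\det H)$. As $\det V|_\Sigma\cong\det V'$, we obtain
\begin{equation}\label{replace}
\ctop E(V|_\Sigma)=\tau^{w-1}\ctop E(V').
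\end{equation}

The special fiber of $\bM_{j\gamma}$ is the total space of $E(N)$ over $\overline{\mathcal M}_{0,0}(\Sigma,j)$. The definition of $V'$ and the Euler sequence of $\Sigma$ give exact sequences
\begin{gather*}
0\to E(N)\to E(V')\to H^1(h^*\cO(-2))\otimes\chi\to0,\\
0\to\cO\to H^1(h^*\cO(-2))\to H^1(h^*\cO(-1))^{\oplus2}\to0 .
\end{gather*}
The factor $\ctop E(N)$ cuts out the zero section, which has dimension $2j-2$ and maps to the point $j\Sigma$. By \eqref{AM}, the remaining factor integrates to $\tau/j^3$ over it. With \eqref{replace}, this proves the first formula.

For $j=1$, all stable maps in the special fiber are embeddings. By Lemma \ref{theta}, $\theta$ is an isomorphism along the special fiber of $\bG_\gamma$. So $\sigma'_\gamma|_0=\kappa'_\gamma|_0$.

Let $j\ge2$. The tautological section of $N\otimes\chi$ induces an invariant section of $E(V')$ on the special fiber of $\bS_{j\gamma}$. Suppose that it vanishes at a minimal map $g:C\to\cY_0$. Then $g$ is given by $h$ and a section of $h^*\cO(-2)$. This section is zero by \eqref{split}, so $g$ factors through a map of degree $j$ onto $\Sigma$. This contradicts minimality. (Compare the argument for contractible curves in \cite{Katz}.) So the section vanishes nowhere, and $\ctop E(V')=0$.
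\end{proof}

\begin{prop}\label{vanish}
All the $b_\gamma$ are zero.
\end{prop}

\begin{proof}
Suppose not, and let $\gamma=\beta/m$ be the class of largest degree with $b_\gamma\ne0$. By \eqref{triangular}, $b_\beta=0$. So $m\ge2$ and $\Delta\cdot\gamma=0$. Choose a smooth rational curve $\Sigma\subset Y'$ of class $\gamma$, and consider the family (II).

Every complete curve in $\cY_0$ is finite over $\Sigma$, so its class is a positive multiple of $\gamma$. Hence, if $\gamma'\in I$ is not a multiple of $\gamma$, then $\bS_{\gamma'}$ and $Z_{\gamma'}$ have no points over $t=0$. By \eqref{triangular}, the right side of \eqref{defect} therefore equals $\pm b_\gamma\tilde\kappa_\gamma$, up to a cycle disjoint from the fiber $t=0$.

Now push \eqref{defect} forward to $\cB$ and restrict it to $t=0$. Lemma \ref{local} gives
\[ \frac{\tau^w}{m^3}[m\Sigma]-\frac1{m^3}\,\tau^w[m\Sigma]=\pm b_\gamma\,\tau^w[m\Sigma]. \]
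The only invariant complete curve in $\cY_0$ is $\Sigma$. So $m\Sigma$ is the only fixed cycle of class $\beta$, and $[m\Sigma]\neq0$ after inverting $\tau$, by the localization theorem. Thus $b_\gamma=0$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thmB}}\label{end}
For the family (I), Proposition \ref{vanish} gives
\begin{equation}\label{upstairs}
\kappa'_\beta=\sum_{\beta/m\in I}\frac1{m^3}\,\mu_{m*}\sigma'_{\beta/m}\quad\text{in }A_*^\TT(\bC_\beta(Y')).
\end{equation}
It remains to return from $Y'$ to $Y$. The tautological section of $W$ induces invariant sections of $E^M(W)$ and $E^S(W)$, which vanish exactly at the maps into $Y$. The first cuts out $\bM_\gamma(Y)$ transversely.

Suppose that $g\in\bS_\gamma(Y')$ maps into $Y$. Compose the nearby minimal maps with the affine projection $Y'\to Y$. The results are finite, and they are minimal because stability is an open condition. So $g$ is a limit of minimal maps $\PP^1\to Y$. Hence the zero set of the second section is $\bS_\gamma(Y)$. At a general point of this set the domain is $\PP^1$. There $\bS_\gamma(Y')$ is locally isomorphic to $\bM_\gamma(Y')$ by Proposition \ref{closed}, so the section is transverse.

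The equivariant top Chern class of $E^M(V_a)$ or $E^S(V_a)$ is its class $e_{\lambda_a}$. Therefore $\kappa'_\gamma=i_*\kappa_\gamma$ and $\sigma'_\gamma=i_*\sigma_\gamma$, where $i:\bC_\gamma(Y)\to\bC_\gamma(Y')$ is the inclusion. Its image is the fixed locus of the last factor of $\TT$. The equivariant Chow group of a trivial action has no torsion for the equivariant parameter, so $i_*$ is injective by the localization theorem. Theorem \ref{thmB} now follows from \eqref{upstairs}. \qed

\section{Instanton number calculation}

We return to the spaces $\bM_\beta$ and $\bS_\beta$ for $Y$. Let $V$ be globally generated with $c_1(V)=c_1(Y)$, and let $X\subset Y$ be the zero locus of a transverse section. The induced section of $E^S(V)$ vanishes exactly at the sheaves in $\bS_\beta$ which are $\cO_X$-modules.

For $\xi_1,\dots,\xi_l\in A^*(Y)$, let $\langle\xi_1,\dots,\xi_l\rangle_\beta$ be the genus zero Gromov--Witten invariant of $X$, summed over the classes mapping to $\beta$. Let $\hat\xi$ be the incidence class on $\bM_\beta$ or $\bS_\beta$, obtained by pulling $\xi$ back to the universal curve and pushing it down.

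\begin{coro}\label{CY}
For every $\beta$ and every $l\ge0$,
\[
\langle\xi_1,\dots,\xi_l\rangle_\beta=\sum_{m\mid\beta}m^{l-3}\int_{\bS_{\beta/m}}\ctop(E^S(V))\,\hat\xi_1\cdots\hat\xi_l .
\]
\end{coro}

\begin{proof}
By \cite{KKP}, the left side is $\int_{\bM_\beta}\ctop(E^M(V))\,\hat\xi_1\cdots\hat\xi_l$. The universal cycle defines an incidence operator on $A_*(\bC_\beta)$, which corresponds to $\hat\xi$ under both $p_*$ and $q_*$. Moving this operator past $\mu_{m*}$ multiplies it by $m$. Apply $l$ such operators to Theorem \ref{thmB} at $\lambda=0$, and take degrees.
\end{proof}

For the quintic and $l=0$, these are the equations which define $n_d$. This proves Corollary \ref{quintic}. For example, the Chern number for $d=4$ is $242467530000$.

Negative bundles can be treated as well. Let $L_1,\dots,L_s$ be ample line bundles with $\sum c_1(L_a)=c_1(Y)$, and put $U=\bigoplus L_a^{-1}$. The total space of $U$ is a local Calabi--Yau variety.

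\begin{coro}
The second formula of Theorem \ref{thmB} holds for the classes $e_\lambda$ of the bundles $H^1(f^*U)$ on $\bM_\beta$ and $H^1(F\otimes U)$ on $\bS_\beta$.
\end{coro}

\begin{proof}
Choose an exact sequence of bundles $0\to U\to\cO^{\oplus k}\to V\to0$. Then $V$ is globally generated and $c_1(V)=c_1(Y)$. The pull-back of $U$ has no sections under a stable map, nor under a minimal map by \eqref{split}. So on both spaces there is an exact sequence $0\to\cO^{\oplus k}\to E(V)\to H^1(U)\to0$. Apply Theorem \ref{thmB} to $V$ and divide by $\lambda^k$.
\end{proof}

\begin{exam}\label{conics}
We check the formulae for plane conics. Here $\bS=\bC=\PP^5$, with hyperplane class $H$. The bundle $H^1(F(-3))$ has total Chern class $(1-H)^6$. Its top Chern number is $-6$, which is the degree two instanton number of local $\PP^2$.

The coarse space of $\bM$ is the blow-up of $\PP^5$ along the Veronese surface $\Xi$ of double lines. Let $D$ be the exceptional divisor. The bundle $E^S(\cO(1))$ is trivial, while $c_1(E^M(\cO(1)))=D/2$. For $V_1=V_2=V_3=\cO(1)$, the coefficient of $(\lambda_1\lambda_2\lambda_3)^2$ in Theorem \ref{thmB} reads
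\[ p_*(D/2)^3=\tfrac18[\Xi], \]
as it must, since $\Xi$ has codimension three. With five copies of $\cO(1)$, the class $\Delta$ is no longer nef. The coefficient of $(\lambda_1\cdots\lambda_5)^2$ in $\kappa_2$ is then a zero-cycle of degree $(D/2)^5=51/32$, and both formulae of Theorem \ref{thmB} fail.
\end{exam}

\begin{thebibliography}{99}
\bibitem{CCC} D. Chen, I. Coskun and C. Crissman, \emph{Towards Mori's program for the moduli space of stable maps}, arXiv:0905.2947.
\bibitem{CHK} K. Chung, J. Hong and Y.-H. Kiem, \emph{Compactified moduli spaces of rational curves in projective homogeneous varieties}, arXiv:1010.0068.
\bibitem{CK} K. Chung and Y.-H. Kiem, \emph{Hilbert scheme of rational cubic curves via stable maps}, arXiv:0812.1492.
\bibitem{CoK} D. Cox and S. Katz, \emph{Mirror symmetry and algebraic geometry}, Amer. Math. Soc., 1999.
\bibitem{EG1} D. Edidin and W. Graham, \emph{Equivariant intersection theory}, Invent. Math. 131 (1998).
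\bibitem{EG2} D. Edidin and W. Graham, \emph{Localization in equivariant intersection theory and the Bott residue formula}, Amer. J. Math. 120 (1998).
\bibitem{El} G. Ellingsrud, \emph{Sur le sch\'ema de Hilbert des vari\'et\'es de codimension $2$ dans $\PP^e$ \`a c\^one de Cohen--Macaulay}, Ann. Sci. \'Ecole Norm. Sup. 8 (1975).
\bibitem{ES} G. Ellingsrud and S. A. Str{\o}mme, \emph{Bott's formula and enumerative geometry}, J. Amer. Math. Soc. 9 (1996).
\bibitem{FT} H.-G. Freiermuth and G. Trautmann, \emph{On the moduli scheme of stable sheaves supported on cubic space curves}, Amer. J. Math. 126 (2004).
\bibitem{Fu} W. Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.
\bibitem{FP} W. Fulton and R. Pandharipande, \emph{Notes on stable maps and quantum cohomology}, Proc. Sympos. Pure Math. 62, Part 2, 1997.
\bibitem{EGA} A. Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique III, seconde partie}, Publ. Math. IH\'ES 17 (1963).
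\bibitem{HSS} K. Heinrich, R. Skjelnes and J. Stevens, \emph{The space of twisted cubics}, arXiv:1904.01102.
\bibitem{Ho} M. H{\o}nsen, \emph{A compact moduli space for Cohen--Macaulay curves in projective space}, Ph.D. thesis, MIT.
\bibitem{HL} D. Huybrechts and M. Lehn, \emph{The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge Univ. Press, 2010.
\bibitem{Katz} S. Katz, \emph{Genus zero Gopakumar--Vafa invariants of contractible curves}, arXiv:math/0601193.
\bibitem{KKP} B. Kim, A. Kresch and T. Pantev, \emph{Functoriality in intersection theory and a conjecture of Cox, Katz, and Lee}, J. Pure Appl. Algebra 179 (2003).
\bibitem{KP} B. Kim and R. Pandharipande, \emph{The connectedness of the moduli space of maps to homogeneous spaces}, arXiv:math/0003168.
\bibitem{Kol} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.
\bibitem{Kon} M. Kontsevich, \emph{Enumeration of rational curves via torus actions}, in The moduli space of curves, Progr. Math. 129, 1995.
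\bibitem{Ma} Yu. Manin, \emph{Generating functions in algebraic geometry and sums over trees}, in The moduli space of curves, Progr. Math. 129, 1995.
\bibitem{Pa} J. Pardon, \emph{Universally counting curves in Calabi--Yau threefolds}, arXiv:2308.02948.
\bibitem{Stacks} \emph{The Stacks Project}, chapter Moduli of Curves.
\bibitem{St} J. Stallings, \emph{Topology of finite graphs}, Invent. Math. 71 (1983).
\bibitem{Vi} A. Vistoli, \emph{Intersection theory on algebraic stacks and on their moduli spaces}, Invent. Math. 97 (1989).
\end{thebibliography}

\end{document}
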